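\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{assum}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\E}{\mathbf E}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\bu}{\mathbf u}
\newcommand{\bq}{\mathbf q}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
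\renewcommand{\Im}{\operatorname{Im}}

\title[GOE statistics near Anosov energy levels]{The Bohigas--Giannoni--Schmit conjecture for random perturbations of Schr\"odinger operators near Anosov energy levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_h$ be a time-reversal invariant semiclassical operator on a closed manifold of dimension $d\ge2$, for instance $h^2\Delta_g+V$, whose classical flow is Anosov on an energy surface. We construct Gaussian pseudodifferential perturbations $P_h+h^\alpha Q$, with symbols oscillating at scale $h^\beta$ and $2\beta<\alpha<1$, whose eigenvalues near that energy converge, at the scale $h^d$ of the mean level spacing, to the $\mathrm{Sine}_1$ process.

In particular, for most realizations the distribution of level spacings converges to that of the Gaussian Orthogonal Ensemble. The symbol of the perturbation tends to zero in $C^2$, so all these operators share the classical dynamics of $P_h$.
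\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Level statistics of chaotic systems}
Let $P_h=h^2\Delta_g+V$ be a Schr\"odinger operator on a closed manifold $M$ of dimension $d$, with principal symbol $p$. By Weyl's law, the mean density of its eigenvalues at a regular energy $E$ is
\[\varrho_h(E):=(2\pi h)^{-d}\mu_{\rm L}(\Sigma_E),\qquad \Sigma_E:=p^{-1}(E),\]
where $\mu_{\rm L}$ is the Liouville measure. Suppose that the classical flow on $\Sigma_E$ is chaotic. Bohigas, Giannoni and Schmit \cite{BGS84} conjectured that the unfolded levels $\varrho_h(E)(E_j-E)$ are then distributed like the bulk eigenvalues of the Gaussian Orthogonal Ensemble (GOE). The limiting point process of the latter, normalized to have intensity one, is denoted by $\mathrm{Sine}_1$.

Arithmetic surfaces show that the conjecture can only hold generically \cite{LS94}. One way to give this a meaning, proposed by Zirnbauer (see \cite{NZi02}), is to work with an ensemble of operators having the same classical limit. The ensemble should respect locality in phase space, since adding a full random matrix produces GOE statistics whatever the dynamics. In this paper we prove the conjecture, at the scale of individual levels, for an ensemble of small pseudodifferential perturbations.

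\subsection{Earlier work}
The arguments of Berry \cite{Ber85}, Sieber--Richter \cite{SR01} and M\"uller et al.\ \cite{M+04} in support of the conjecture apply the Gutzwiller trace formula up to the Heisenberg time $h^{1-d}$. They are not rigorous. Ingremeau and Vogel \cite{IV23} introduced random perturbations $h^\alpha Q$ oscillating at scale $h^\beta$, with $2\beta<\alpha$, which randomize quantum phases while being classically negligible. Moy proved a trace formula for this class up to times $c|\log h|$ \cite{Moy26a}. He deduced that, on surfaces, smooth eigenvalue counts have Gaussian fluctuations with the random matrix variance in windows of width at least $h/(c|\log h|)$ \cite{Moy26b}. Such a window still contains about $h^{1-d}/|\log h|$ levels. Related results on smooth statistics of random surfaces of large genus are due to Rudnick \cite{Rud23} and Naud \cite{Nau22}.

In random matrix theory, microscopic universality is known for matrices with a small GOE component \cite{LSY19}, for various band matrices \cite{XYYY24,YY25}, and has recently been announced for random regular graphs of fixed degree \cite{Ope26}. Our situation is closer to the Anderson model, in that the number of random variables is only of the order of the number of relevant levels. For that model, Black, Drogin and Hern\'andez \cite{BDH25} proved quantum diffusion by combining Gaussian integration by parts with a Poincar\'e inequality governed by $\ell^4$ norms of the resolvent. We use their idea at each step of an iteration.

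\subsection{Main results}
Let $M$ be a closed manifold of dimension $d\ge2$ with a smooth density, and set $n:=d-1$.

\begin{assum}\label{as:1}
$P_h$ is a self-adjoint, elliptic, classical $h$-pseudodifferential operator of positive order on $M$, with principal symbol $p$, and it commutes with complex conjugation. The level $\Sigma_{E_0}$ is regular, connected and disjoint from the zero section. The Hamiltonian flow $\Phi^t$ of $p$ is Anosov on $\Sigma_{E_0}$.
\end{assum}

An example is $h^2\Delta_g+V$ on a connected negatively curved manifold, with $E_0$ large enough. The assumption persists for $E$ in a compact interval $I$ around $E_0$.

Near each point of $\Sigma_{E_0}$ there are symplectic coordinates $(s,\sigma;x)\in T^*\R\times T^*\R^n$ with $\sigma=p-E_0$, and a microlocally unitary Fourier integral operator conjugating $P_h-E_0$ to $hD_s$ \cite[Ch.~12]{Zwo12}. After shrinking $I$, fix small $s_0,b>0$ and finitely many such \emph{flow boxes}, indexed by $a$. We require that each is defined for $|s|\le10s_0$, $|x|\le3b$ (sup norm) and energies near $I$, and that the \emph{cores} $\{|s|<s_0/2,\ |x|<b\}$ cover $p^{-1}(I)$. Let $\cT_a:L^2(M)\to L^2(\R_s)\otimes L^2(\R^n_y)$ be the corresponding operator, composed on the right with a cutoff function of $P_h$ which equals $1$ near $I$ and is supported in these energies.

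Fix a real $\chi\in C_c^\infty(-s_0,s_0)$, positive for $|s|\le3s_0/4$, with $\int\chi^2=1$. Let $\mathcal N=\frac1{2h}(|y|^2+|hD_y|^2)-\frac n2$, and let $\tau_x$ be the Weyl translation by $x\in T^*\R^n$. The operator
\[\bq_{x,\ell}:=\tau_x\,\ee^{-\mathcal N/\ell^2}\,\tau_x^*\]
has as Weyl symbol a Gaussian bump of width $\ell\sqrt h$ centered at $x$. Let $X$ be the disjoint union, over the boxes, of the sets $\sqrt h\,\mathbf Z^{2n}\cap\{|x|\le2b\}$. For $x\in X$ in the box $a$, put
\[B^+_{x,\ell}:=\cT_a^*(\chi^2\otimes\bq_{x,\ell})\cT_a,\qquad B_{x,\ell}:=B^+_{x,\ell}+\overline{B^+_{x,\ell}},\qquad \mathcal Q_\ell(\omega):=\ell^{-n}\sum_{x\in X}\omega_xB_{x,\ell}.\]
Thus $\mathcal Q_\ell$ quantizes a time-reversal invariant Gaussian field of unit size, with correlation length $\ell\sqrt h$ across the flow.

\begin{defi}
Let $0<\varepsilon<\gamma$, $\ell_1:=h^{-\gamma}$ and $\ell_2:=h^{-\varepsilon}$. Given independent standard Gaussian variables $\omega_x,\omega'_x$, we set
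\[P_h^\omega:=P_h+h^{1-\varepsilon}\mathcal Q_{\ell_1}(\omega)+h^{1+\gamma}\mathcal Q_{\ell_2}(\omega'),\]
and we denote by $E_j^\omega$ the ordered eigenvalues of $P_h^\omega$.
\end{defi}

With probability $1-\cO(h^\infty)$ one has $P_h^\omega=P_h+h^\alpha\Op_h(q)+\cO(h^\infty)$, where $q$ is real and lies in a bounded subset of $S_\beta^{\rm comp}(T^*M)$, with
\begin{equation}\label{eq:ab}
\alpha=1-\tfrac32\varepsilon,\qquad \beta=\tfrac12-\varepsilon,\qquad\text{so that }2\beta<\alpha<1.
\end{equation}
These are therefore perturbations of the type studied in \cite{Moy26a}.

\begin{thm}[GOE local statistics]\label{thm:main}
Under Assumption \ref{as:1}, there is $\gamma_0>0$ with the following property. If $0<\gamma\le\gamma_0$ and $\varepsilon>0$ is small enough depending on $\gamma$, then for every $E\in I$ the point process
\[\big\{\varrho_h(E)(E_j^\omega-E)\big\}_j\]
converges in law to $\mathrm{Sine}_1$ as $h\to0$.
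\end{thm}

The conjecture was originally stated for the levels of a single operator. That form follows.

\begin{cor}[Level spacings]\label{cor:main}
The empirical distribution of the spacings $\varrho_h(E_j^\omega)(E^\omega_{j+1}-E^\omega_j)$, for $E_j^\omega\in I$, converges weakly, in probability, to the GOE spacing distribution. In particular, there is a deterministic bounded family $q_h\in S^{\rm comp}_\beta(T^*M)$ such that the spacings of $P_h+h^\alpha\Op_h(q_h)$ in $I$ have this limit.
\end{cor}

\begin{rem}
The scope of these results is as follows.
\begin{itemize}
\item The ensemble depends on $\cO(h^{1-d})$ random variables. The weak field $\mathcal Q_{\ell_2}$ has norm $\cO(h^{1+\gamma}|\log h|)$ and is invisible on logarithmic time scales.
\item Hyperbolicity is used in Proposition \ref{prop:log} and Lemma \ref{lem:local}, and quantitative ergodicity in Lemma \ref{lem:poincare}. No mixing rate is needed.
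\item We do not prove the conjecture for the unperturbed operator. The proof requires $\beta$ close to $\frac12$, so it does not cover the random potentials of \cite{Moy26b}. Broken time-reversal symmetry is not treated.
\end{itemize}
\end{rem}

\subsection{Organization of the paper}
In \S\ref{sec:crit} we prove a universality criterion for a fixed matrix perturbed by a Gaussian series of low-rank terms. Its hypotheses only concern an initial energy scale far above the level spacing. As in \cite{YY25}, the randomness is revealed scale by scale, and as in \cite{XYYY24} we end with a comparison to a GOE perturbation. The main point is that the covariance tensor of the series, seen through a shrinking spectral window, converges to that of the GOE.

In \S\ref{sec:prop} we prove a dispersive estimate for the propagator of $P_h^\omega$ up to polynomial times. This is the role of the strong field $\mathcal Q_{\ell_1}$. In \S\ref{sec:ver} we verify the hypotheses of the criterion for the weak field, and conclude.

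\subsection{Notations and conventions}
We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. Scalar products are linear on the right. The letter $L$ denotes a very small positive power of the large parameter, which is $N$ or $h^{-1}$. \emph{From now on, $f\lesssim g$ and $f=\cO(g)$ mean $|f|\le L^Cg$ for large values of this parameter, where $C$ does not depend on the exponent of $L$.} The notation $f\asymp g$ refers to true constants. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability smaller than every negative power of the large parameter. Such estimates on resolvents are made uniform in the spectral parameter by a union bound over a net. The exceptional events are negligible in all the expectations below.

\section{A universality criterion}\label{sec:crit}

\subsection{The setting}
Let $H$ be a real symmetric $N\times N$ matrix and let $(Q_x)_{x\in X}$ be real positive semidefinite matrices. With $g_x$ independent standard Gaussians, put
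\[V:=\sum_xg_xQ_x,\qquad \cS(B):=\sum_xQ_xBQ_x,\qquad |B|_{xy}:=\|Q_x^{1/2}BQ_y^{1/2}\|_2,\]
and $|B|_\infty:=\max_{x,y}|B|_{xy}$. Fix $\delta\in(0,\frac1{20})$, let $\Lambda:=N^{-\delta}$, and let $N^{-1/2}\le T\le\Lambda^{10}$.

\begin{assum}\label{as:2}\leavevmode
\begin{enumerate}
\item[(A1)] One has $\|H\|\le L$, $\#X\le LN$, $\operatorname{rank}Q_x\le L$ and $\sum Q_x\le L$. For $w\ge T$, the matrix $H$ has at most $LNw$ eigenvalues in $[-w,w]$.
\item[(A2)] There is a complex symmetric matrix $R$ with $\|R\|\le L$ such that for each $\tau\in[0,T]$, w.o.p.,
\[|(H+\sqrt\tau V-z)^{-1}-R|_\infty\le\Lambda+L\Im z\qquad\text{for }|\Re z|\le3T,\ \Im z\ge T^2.\]
\item[(A3)] Let $\Pi:=\one(|H|\le T^{1/4})$. There are $c_x\in[0,L]$ such that
\[\|\Pi(\cS(R)-\ii)\Pi\|\le\Lambda,\qquad\Big\|\Pi\Big(\sum c_xQ_x-1\Big)\Pi\Big\|\le\Lambda,\]
and $\varrho:=\pi^{-1}\sum c_x\Tr(Q_x\Im R)\ge N/L$.
\item[(A4)] Let $|E|\le3T$, $t\in[T/2,T]$ and $\nu:=t|H-E-\ii t|^{-1}$. For every matrix $\Gamma$,
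\[\inf_{c\in\C}\|(\Gamma-c)\nu\|_2^2\le\frac Lt\sum_x\|[\nu Q_x\nu,\Gamma]\|_2^2+\Lambda\|\Gamma\|_2^2.\]
\end{enumerate}
\end{assum}

Condition (A2) is a dispersive estimate, (A3) says that the self-energy is scalar near the energy $0$, and (A4) excludes approximate symmetries.

\begin{thm}\label{thm:crit}
For every $\delta$ there is $\varepsilon_0>0$ such that, if Assumption \ref{as:2} holds with $L\le N^{\varepsilon_0}$, then the eigenvalues of $\varrho(H+\sqrt TV)$ converge in law to $\mathrm{Sine}_1$ as $N\to\infty$.
\end{thm}

We will use two Gaussian inequalities. For a smooth Banach-valued function $f$ of $(g_x)$ and an independent copy $(g'_x)$, Pisier's inequality \cite{Pis86} reads
\begin{equation}\label{eq:pisier}
\|f-\E f\|_{L^p}\le\frac\pi2\Big\|\sum g'_x\partial_xf\Big\|_{L^p}.
\end{equation}
For matrices $Z_x$ of size polynomial in $N$, the matrix Khintchine inequality \cite{Tro15} gives, w.o.p.\ and in every $L^p$,
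\begin{equation}\label{eq:nck}
\Big\|\sum g_xZ_x\Big\|^2\lesssim\Big\|\sum Z_xZ_x^*\Big\|+\Big\|\sum Z_x^*Z_x\Big\|.
\end{equation}

\subsection{Regular matrices}
We identify matrices with $\C^N\otimes\C^N$. If $F,F'$ are symmetric, then $F\otimes F'$ is the map $B\mapsto FBF'$, and $\cS=\sum Q_x\otimes Q_x$. For a family of matrices $A=(A_x)$, with norm $\|A\|^2=\sum\|A_x\|_2^2$, set
\[\Psi A:=\sum_xQ_x^{1/2}A_xQ_x^{1/2}.\]
Then $\Psi^*B=(Q_x^{1/2}BQ_x^{1/2})_x$ and $\Psi\Psi^*=\cS$. Moreover $\|\Psi A\|\le L\max\|A_x\|$, so $\|\cS(B)\|\le L|B|_\infty$. Define
\[\kappa:=\|\Psi^*\Im R\|^{-2},\qquad\bu:=\sqrt\kappa\,\Psi^*\Im R.\]
The lower bound on $\varrho$ gives $N\lesssim\kappa^{-1}\lesssim N$. Hence the components of the unit vector $\bu$ are $\cO(N^{-1/2})$. The superscript $\perp$ denotes compression of an operator to $\bu^\perp$.

Let $\mathcal D(t):=\{z:|\Re z|\le T+2t,\ \Im z\ge t/2\}$.

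\begin{defi}
Let $N^{-1}\le t\le T$ and $\phi\ge\Lambda^{1/2}$. A real symmetric matrix $H'$ is \emph{$(t,\phi)$-regular} if $\|H'-H\|\lesssim\sqrt T$ and $|(H'-z)^{-1}-R|_\infty\lesssim\phi+\Im z$ on $\mathcal D(t)$.
\end{defi}

Fix such a matrix and an energy $|E|\le T+t$. Spectral parameters will have the form $z=E\pm\ii\eta$ with $\eta\ge0$. We set
\begin{gather*}
F(z):=(H'-z\mp\ii t)^{-1},\qquad\mu:=|H'-E-\ii t|^{-1},\qquad v:=\sqrt{t\kappa}\,\mu,\\
\wh B:=\mu^{-1/2}B\mu^{-1/2},\qquad\wh\Psi A:=\sqrt t\,\mu^{1/2}(\Psi A)\mu^{1/2},\\
K(z,z'):=t\Psi^*(F(z)\otimes F(z'))\Psi=\wh\Psi^*(\wh F(z)\otimes\wh F(z'))\wh\Psi.
\end{gather*}
Note that $\|\wh F\|\le1$. By the spectral theorem,
\begin{equation}\label{eq:abs}
\mu\le C\int_t^{4L}\Im(H'-E-\ii y)^{-1}\frac{\dd y}y.
\end{equation}

\begin{lem}\label{lem:reg}
The following estimates hold.
\begin{enumerate}
\item[(i)] $|\mu|_\infty$, $\|(\mu^{1/2}\otimes1)\Psi\|$ and $\|\wh\Psi\|$ are $\cO(1)$. For every matrix $B$,
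\begin{equation}\label{eq:ch1}
|B|_\infty\lesssim\|\wh B\|,\qquad t\sum_x|\Tr(Q_x\mu^{1/2}B\mu^{1/2})|^2\lesssim\|B\|_2^2.
\end{equation}
\item[(ii)] $\Tr\mu\lesssim N$, and $\Im\Tr(H'-z)^{-1}=\pi\varrho(1+\cO(\phi))$ for $z\in\mathcal D(t)$ with $\Im z\le T^{3/4}$.
\item[(iii)] $t\|\mu^{1/2}(\cS(R)-\ii)\mu^{1/2}\|\lesssim\Lambda$ and $\|\wh\Psi\bu-v\|_2\lesssim\phi$.
\item[(iv)] $K\bu$ and $K^*\bu$ equal $\lambda\bu+\cO(\phi)$ for some $\lambda\in[0,1]$. One has $\lambda=0$ if $z,z'$ lie in the same half-plane.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{1.} By \eqref{eq:abs}, $\Tr(Q_x\mu)\lesssim1$. Hence $\sum\mu^{1/2}Q_x\mu^{1/2}\otimes Q_x\lesssim1$, which bounds $(\mu^{1/2}\otimes1)\Psi$. Since $t\mu\le1$, it also bounds $\wh\Psi$. By the rank condition, the sum in \eqref{eq:ch1}, with its factor $t$, is at most $L\|\wh\Psi^*B\|^2$.

\textbf{2.} Let $\Pi'=\one(|H'|\le\sqrt T)$. Then $\|(1-\Pi)\Pi'\|\le T^{-1/4}\|H\Pi'\|\lesssim T^{1/4}$. Thus the two inequalities of (A3) hold for $\Pi'$, with error $\cO(\Lambda)$. By (A1) and the min-max principle, the eigenvalues outside $[-\sqrt T,\sqrt T]$ contribute $\cO(N\Im z/\sqrt T)$ to $\Im\Tr(H'-z)^{-1}$. For the others we replace $1$ by $\sum c_xQ_x$ and use regularity. This gives the asymptotics in (ii), and the bound $\Im\Tr(H'-z)^{-1}\lesssim N$ for $\Im z\le\sqrt T$. For larger $\Im z$ that bound follows from (A1). Now apply \eqref{eq:abs}.

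\textbf{3.} The first claim of (iii) follows from $\|(1-\Pi')t\mu\|\le C\sqrt T$. Next, $\wh\Psi\bu-v=\sqrt{t\kappa}\,B$ with $B=\mu^{1/2}(\Im\cS(R)-1)\mu^{1/2}$, and $\|B\|_2^2\le\|B\|\|B\|_1\lesssim\Lambda N/t$.

\textbf{4.} By (iii), $K\bu=t\sqrt\kappa\,\Psi^*(F(z)F(z'))+\cO(\phi)$. For opposite half-planes, the resolvent identity gives the claim with $\lambda=2t/(2t+\eta+\eta')$. For the same half-plane, $F(z)F(z')$ is an average of $(H'-\zeta)^{-2}$ over a vertical segment. Cauchy's estimate on discs of radius $t/2$, together with (i), gives
\[t|(H'-\zeta)^{-2}|_\infty\lesssim\min(\phi+|\Im\zeta|,\ t/|\Im\zeta|)\lesssim\phi.\]
Finally, $K(z,z')^*=K(\bar z,\bar z')$.
\end{proof}

\subsection{Adding a portion of the noise}
Let $G(z):=(H'+\sqrt tV-z)^{-1}$. We claim that, w.o.p.,
\begin{equation}\label{eq:apriori}
\big\||F(z)|^{-1/2}G(z)|F(z)|^{-1/2}\big\|\lesssim1+t/\eta.
\end{equation}
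Indeed, let $t^\sharp=L^Ct$ and $\mu_\sharp=|H'-E-\ii t^\sharp|^{-1}$. Since $\|\cS(\mu_\sharp)\|\lesssim1$, \eqref{eq:nck} shows that for $C$ large
\begin{equation}\label{eq:half}
\|\mu_\sharp^{1/2}\sqrt tV\mu_\sharp^{1/2}\|\le\tfrac12.
\end{equation}
A Neumann series proves \eqref{eq:apriori} for $\eta\ge t^\sharp$. For smaller $\eta$, put $\zeta=E\pm\ii t^\sharp$ and use
\[G(z)=G(\zeta)+(z-\zeta)G(\zeta)^2+(z-\zeta)^2G(\zeta)G(z)G(\zeta).\]

We now restrict to $\eta\ge t/(2r)$, where $r$ is a power of $N$ exceeding all the powers of $L$ that occur. We write $f\preceq g$ if $f\le r^Cg$ with $C$ an \emph{absolute} constant. Thus $\|\wh G\|\preceq1$.

Let $G_j=G(z_j)$ act on the $j$-th factor of $(\C^N)^{\otimes k}$. Put $\mathbf G=G_1\cdots G_k$ and $D=\cS(G)\mp\ii$. Gaussian integration by parts in $G_1=F_1-F_1(\sqrt tV\pm\ii t)G_1$ gives
\begin{equation}\label{eq:ibp}
\E\mathbf G=F_1\E[G_2\cdots G_k]+t\,\E[F_1D_1\mathbf G]+t\sum_{j\ge2}\E[F_1G_j\cS_{1j}\mathbf G],
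\end{equation}
where $\cS_{1j}$ acts on the factors $1$ and $j$. By Lemma \ref{lem:reg}(iii) and $\|F\|\le(t+\eta)^{-1}$,
\begin{equation}\label{eq:D}
t\big\||F|^{1/2}D|F|^{1/2}\big\|\lesssim\phi+\tfrac t{t+\eta}|G-F|_\infty,\qquad\|t\,\wh{FDG}\|\preceq\phi+\tfrac t{t+\eta}|G-F|_\infty.
\end{equation}

\begin{prop}[Bethe--Salpeter equation]\label{prop:BS}
Assume that $H'+\sqrt tV$ is $(t/r,\phi)$-regular w.o.p. Let $G=G(z)$, $G'=G(z')$ and $K=K(z,z')$. If $\|(1-K^\perp)^{-1}\|\lesssim1$, then w.o.p.\ the operator $\mathcal K:=t\Psi^*(G\otimes G')\Psi$ satisfies
\[\|\mathcal K^\perp\|\lesssim\|K^\perp\|+r^C\phi.\]
\end{prop}

\begin{proof}
\textbf{1.} We show that $\|\mathcal K-\E\mathcal K\|\preceq\phi$. The derivative $\partial_x\mathcal K$ is the sum of $Z_x=-t^{3/2}\Psi^*(GQ_xG\otimes G')\Psi$ and a similar term. One has
\[\sum_xZ_xZ_x^*=t^3\Psi^*(G\otimes1)\Big[\sum_y\cS(GQ_yG^*)\otimes G'Q_yG'^*\Big](G^*\otimes1)\Psi.\]
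Say $\Im z>0$, and suppose first $\eta\le\phi$. Then $GQ_yG^*\le2RQ_yR^*+2(G-R)Q_y(G-R)^*$. The second term contributes $\cO(\phi^2)\|G'\|^2\preceq\phi^2t^{-2}$ to the bracket. The first contributes $\preceq t^{-1}$, because $\|G'Q_yG'^*\|\preceq t^{-1}$ and $\sum_y\cS(RQ_yR^*)\lesssim1$. Since $\|\Psi^*(G\otimes1)\|^2\preceq t^{-1}$, we get $\sum Z_xZ_x^*\preceq\phi^2+t$. If $\eta\ge\phi$, the trivial bound $t^3\eta^{-4}\|G'\|^2\preceq t\phi^{-4}$ suffices. The operator $Z_x^*$ has the same form as $Z_x$, so \eqref{eq:pisier} and \eqref{eq:nck} prove the claim.

\textbf{2.} By \eqref{eq:ibp} with $k=1$ and \eqref{eq:D}, $\|\E\wh G'-\wh F(z')\|\preceq\phi$. Using \eqref{eq:ibp} with $k=2$ and step \textbf{1}, we obtain $\mathcal K=K+K\mathcal K+\cO(r^C\phi)$. By Lemma \ref{lem:reg}(iv), this gives $(1-K^\perp)\mathcal K^\perp=K^\perp+\cO(r^C\phi)$.
\end{proof}

At the initial scale, the invertibility of $1-K^\perp$ comes from (A4).

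\begin{lem}[Initial spectral gap]\label{lem:gap}
Let $H'=H$, $t\in[T/2,T]$ and $K=K(E+\ii0,E\pm\ii0)$. Then $\Re K^\perp\le1-L^{-C}$.
\end{lem}

\begin{proof}
\textbf{1.} The matrix $O=\wh F(E+\ii0)$ is unitary, with $\Im O=t\mu=\nu$. We have $K=\wh\Psi^*(O\otimes O')\wh\Psi$ with $O'\in\{O,\bar O\}$. For $s\ge\Lambda$ let $\Pi_s=\one(\nu\ge s)\le\Pi$. By Lemma \ref{lem:reg}(i), (A2) and (A3),
\begin{equation}\label{eq:tail}
\|((1-\Pi_s)\otimes1)\wh\Psi\|^2\lesssim s,\qquad\Pi_s\cS(t\mu^2)\Pi_s=\Pi_s+\cO(\Lambda).
\end{equation}
The compression of $\wh\Psi\wh\Psi^*$ by $\Pi_s\otimes\Pi_s$ is self-adjoint and preserves positivity. It sends $\Pi_s\mu$ to a matrix bounded by $(1+\cO(\Lambda))\Pi_s\mu$. Its spectral radius is therefore at most $1+\cO(\Lambda)$. Taking $s=\Lambda$, we find $\|\wh\Psi\|\le1+\cO(\Lambda^{1/2})$.

\textbf{2.} Let $A\perp\bu$ be a unit vector with $\Re\langle A,KA\rangle\ge1-g$, where $\Lambda^{1/4}\le g\le\frac12$. We must show $1\lesssim g$. Put $B=\wh\Psi A$ and $s=g^{1/4}$. In an eigenbasis of $H$,
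\[\|B\|_2^2\ge1-g,\qquad\sum_{i,j}|B_{ij}|^2|1-O_iO'_j|^2\le4g.\]
If $O'=O$, then $|1-O_iO_j|\ge\nu_i$. With \eqref{eq:tail} this gives $1\lesssim g/s^2+s$, as required.

\textbf{3.} If $O'=\bar O$, then $\sum|B_{ij}|^2(\nu_i-\nu_j)^2\le4g$. Let $B'=\Pi_sB\Pi_s=B+\cO(\sqrt s)$ and $\Gamma=\nu^{-1/2}B'\nu^{-1/2}$. Both $\nu\Gamma$ and $\Gamma\nu$ equal $B'+\cO(\sqrt g/s)$ in Hilbert--Schmidt norm. Also $\|\wh\Psi^*B\|\ge\|B\|_2^2\ge1-g$. Expanding the squares and using \eqref{eq:tail},
\[\frac1t\sum_x\|[\nu Q_x\nu,\Gamma]\|_2^2=(1+\cO(\Lambda))\big(\|\nu\Gamma\|_2^2+\|\Gamma\nu\|_2^2\big)-2\|\wh\Psi^*B'\|^2\lesssim g^{1/8}.\]
By (A4), $B$ lies within $\cO(g^{1/16})$ of $\C v$. But $\langle v,B\rangle=\cO(\Lambda^{1/2})$, because $\wh\Psi^*v=\sqrt\kappa\,\Psi^*(t\mu^2)=\bu+\cO(\Lambda)$. Moreover $1\lesssim\|v\|_2$ by Lemma \ref{lem:reg}(ii). Hence $1\lesssim g^{1/16}$.
\end{proof}

\subsection{Iteration}
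Let $c_1>0$ be a small absolute constant, and put $\theta:=\Lambda^{c_1}$ and $r:=\theta^{-c_1}$. Every factor $r^C$ below is then at most $\theta^{-1/2}$. Set $t_1=T\theta^4$ and $t_{i+1}=t_i/r$. Let $m$ be the last index with $Nt_m\ge\theta^{-10}$; it is bounded in terms of $\delta$. Finally, let
\[t_*:=t_m/\theta,\qquad t_0:=T-t_1-\dots-t_{m-1}-t_*\in[T/2,T].\]
With independent copies $V_i$ of $V$, define $H_0=H$ and $H_{i+1}=H_i+\sqrt{t_i}V_i$. Then $H+\sqrt TV$ has the same law as $H_m+\sqrt{t_*}V$.

\begin{prop}\label{prop:iter}
For $1\le i\le m$, w.o.p., the matrix $H'=H_i$ has the following properties at the scale $t=t_i$.
\begin{enumerate}
\item[(P1)] It is $(t,\theta^3)$-regular.
\item[(P2)] $t\max_x\sum_y|(H'-z)^{-1}|_{xy}^4\lesssim\theta^8$ on $\mathcal D(t)$.
\item[(P3)] $\|\wh\Psi A\|_2\lesssim\theta\|A\|$ for $A\perp\bu$ and $|E|\le T+t$.
\end{enumerate}
\end{prop}

\begin{proof}
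\textbf{1.} Let $i=1$, and let $G$ be the resolvent of $H_1$. Property (P1) follows from (A2). Since $\sum_y|G|_{xy}^2\lesssim\Tr(Q_x\Im G)/\eta$ and $\sum_y|R|^2_{xy}\lesssim1$, splitting $G=R+(G-R)$ gives
\begin{equation}\label{eq:first}
t_1\sum_y|G|_{xy}^4\lesssim\Lambda^2,
\end{equation}
whence (P2). By \eqref{eq:abs}, (P3) will follow from
\begin{equation}\label{eq:P3}
t_1\big\|\big(\Psi^*(\Im G(z)\otimes\Im G(z'))\Psi\big)^\perp\big\|\lesssim\theta^2,\qquad\eta,\eta'\ge t_1.
\end{equation}
If $\max(\eta,\eta')\ge T\theta^2$, this is a consequence of Lemma \ref{lem:reg}(i) for $H_1$. Otherwise the operators $K$ associated with $(H,t_0)$ are within $\cO(\theta^2)$ of those of Lemma \ref{lem:gap} or their adjoints. Proposition \ref{prop:BS}, with ratio $t_0/t_1$ and $\phi=\Lambda^{1/2}$, then gives $\|\mathcal K^\perp\|\lesssim1$. This implies \eqref{eq:P3}.

\textbf{2.} Now fix $H'$ satisfying (P1)--(P3) at the scale $t=t_i$, and let $z\in\mathcal D(t/r)$. For a large fixed $p$, put
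\[\Delta:=\E G-F,\qquad\varsigma:=\sqrt t\,\max_x\Big\|\Big(\sum_y|G|_{xy}^4\Big)^{1/2}\Big\|_{L^p}.\]
Let $\Theta$ be the symmetric matrix $(|G|_{xy}^2)_{x,y}$. Since $\partial_wG=-\sqrt t\,GQ_wG$,
\begin{equation}\label{eq:grad}
\sum_w|\partial_wG|_{xy}^2\le t(\Theta^2)_{xy}.
\end{equation}
By \eqref{eq:pisier}, \eqref{eq:ibp} and \eqref{eq:D}, it follows that
\begin{equation}\label{eq:Delta}
\big\||G-\E G|_\infty\big\|_{L^p}\lesssim\varsigma,\qquad\|\wh\Delta\|\preceq\theta^3+|\Delta|_\infty+\varsigma=:\psi.
\end{equation}

\textbf{3.} We estimate $\varsigma$. For $f\in\C^X$, write $\sum f_xQ_x=\Psi A$, where $A_x$ is $f_x$ times the projector onto the range of $Q_x$. Then $(\Theta f)_y=\Tr(Q_yG(\Psi A)G^*)$. By \eqref{eq:ch1} and (P3),
\[t\|\Theta f\|_{\ell^2}\preceq\|\wh\Psi A\|_2\lesssim\theta\|f\|_{\ell^2}+N^{-1/2}\|f\|_{\ell^1}.\]
Take for $f$ a row of $\Theta$, so that $\|f\|_{\ell^1}\preceq1/t$. Apply \eqref{eq:pisier} in the $\ell^4$ sum over $y$ of the Hilbert--Schmidt spaces, and use \eqref{eq:grad}. This shows that $G-\E G$ contributes $\preceq\theta\varsigma+(Nt)^{-1/2}$ to $\varsigma$. By (P2), $F$ contributes $\cO(\theta^4)$. By \eqref{eq:ch1} with $B=\wh\Delta^*\mu^{1/2}Q_x\mu^{1/2}\wh\Delta$, the matrix $\Delta$ contributes $\cO(\|\wh\Delta\|^2)$. After absorbing the term $\theta\varsigma$, we get
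\begin{equation}\label{eq:b1}
\varsigma\lesssim\theta^4+r^C\psi^2.
\end{equation}

\textbf{4.} We estimate $|\Delta|_\infty$. By \eqref{eq:ibp},
\[\Delta-tF\cS(\Delta)F=tF(\cS(F)-\ii)F+tF(\E D)\Delta+tF\,\E[(D-\E D)G].\]
The right-hand side is $\cO(\theta^3+r^C(\psi^2+\varsigma))$ for $|\cdot|_\infty$. Applying $\Psi^*$ to the left-hand side gives $(1-K)\Psi^*\Delta$ with $K=K(z,z)$. By (P3) and Lemma \ref{lem:reg}(iv), $\|K\|\le\theta$. For the norm $\max_x\|A_x\|_2$, the operator $K$ has norm $\cO(1)$, and $K^j$ has norm at most $\theta^j\sqrt{\#X}$. This is less than $\frac12$ for some $j$ depending only on $\delta$. Hence $(1-K)^{-1}$ is $\cO(1)$ for that norm, and
\begin{equation}\label{eq:b2}
|\Delta|_\infty\lesssim\theta^3+r^C(\psi^2+\varsigma).
\end{equation}

\textbf{5.} If $\psi\le\theta^{5/2}$, then \eqref{eq:b1} and \eqref{eq:b2} give $\varsigma\lesssim\theta^4$ and $\psi\lesssim\theta^3$. The quantity $\psi$ is deterministic and continuous in $\eta$, and it is $\cO(\theta^3)$ for $\eta\ge N$. These bounds therefore hold on all of $\mathcal D(t/r)$. As $p$ is arbitrary, (P1) and (P2) hold w.o.p.\ at the next scale.

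By (P3), $\|K(z,z')^\perp\|\lesssim\theta^2$ for all $z,z'$. Proposition \ref{prop:BS} with $\phi=\theta^3$ gives $\|\mathcal K^\perp\|\lesssim\theta^2$. Property (P3) at the next scale follows from \eqref{eq:abs}.
\end{proof}

\subsection{Isotropy of the covariance}
Let $\mathcal C\in(\C^N)^{\otimes4}$ be the covariance tensor $\mathcal C_{ijkl}=\E V_{ij}V_{kl}$. Let $\mathcal J$ be the span of the three invariant tensors
\[\mathbf J_1=\delta_{ij}\delta_{kl},\qquad\mathbf J_2=\delta_{ik}\delta_{jl},\qquad\mathbf J_3=\delta_{il}\delta_{jk}.\]
We take $E=0$ and use the norm $\|\cA\|_\mu^2:=\langle\cA,\mu^{\otimes4}\cA\rangle$, which increases with $\mu$. Let $d_i$ be the distance from $\mathcal C$ to $\mathcal J$ in this norm, for $\mu=|H_i-\ii t_i|^{-1}$.

\begin{prop}\label{prop:iso}
One has $\E[t_md_m^2]\lesssim N\Lambda^2$.
\end{prop}

\begin{proof}
Since $\|\mathcal C\|_\mu^2=\sum_{x,y}|\mu|_{xy}^4$, the bounds \eqref{eq:abs} and \eqref{eq:first} give $t_1d_1^2\lesssim N\Lambda^2$. It suffices to prove $\E[d_{i+1}^2\,|\,H_i]\lesssim r\,d_i^2$ when $H'=H_i$ satisfies (P1)--(P3). Let $t=t_i$ and $z_j=\pm\ii\eta_j$, with $\eta_j\ge t/r$.

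\textbf{1.} By (P3) and Lemma \ref{lem:reg}(iii), $\wh\Psi\wh\Psi^*=vv^\top+\cO(\theta^2)$, where $v$ is viewed as a vector of norm $\cO(1)$. After conjugation by the weights, the $j$-th term of the sum in \eqref{eq:ibp} is thus, up to $\cO(r^C\theta^2)$,
\begin{equation}\label{eq:ladder}
\E\Big[(\wh F_1v\wh G_j)(\wh G_1v\wh G_j)^\top\otimes\bigotimes_{l\ne1,j}\wh G_l\Big].
\end{equation}
The matrix $v$ has operator norm $\cO((Nt)^{-1/2})$. By the Gaussian Poincar\'e inequality and \eqref{eq:ch1}, the covariance operators of the two random vectors in \eqref{eq:ladder} have norm $\preceq(Nt)^{-1}$. By Cauchy--Schwarz, we may replace these vectors by their means at the cost $\cO(r^C\theta^5)$.

\textbf{2.} Put $v_{jl}=\wh F_jv\wh F_l$. By \eqref{eq:Delta}, the first mean is $v_{1j}+\cO(r^C\theta^3)$. By the resolvent identity, the second is
\[e_{1j}v_{1j}+\sqrt{t\kappa}\,\frac{\wh\Delta(z_1)-\wh\Delta(z_j)}{z_1-z_j}.\]
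Here $e_{jl}=1+2t/(\eta_j+\eta_l)$ if $z_j,z_l$ lie in opposite half-planes, and $e_{jl}=1$ otherwise. From $\Delta=tF\,\E[DG]$ we get $\|\wh\Delta\|_1\preceq t\Tr\mu$, so $\|\wh\Delta\|_2^2\preceq\theta^3Nt$. The last term is therefore $\cO(r^C\theta^{3/2})$; in the case of equal half-planes we use Cauchy's estimate for $\Delta$. Iterating \eqref{eq:ibp}, we find
\begin{equation}\label{eq:wick}
\E\bigotimes_{j=1}^4\wh G_j=\sum_\pi\ \bigotimes_{\{j,l\}\in\pi}e_{jl}\,v_{jl}v_{jl}^\top\otimes\bigotimes_{j\text{ unpaired}}\wh F_j+\cO(r^C\theta^{3/2})
\end{equation}
in operator norm, where $\pi$ runs over the partial pairings of $\{1,2,3,4\}$.

\textbf{3.} Let $\cA\in\mathcal C+\mathcal J$ have minimal norm $d_i$, and let $\widetilde\cA=(\mu^{1/2})^{\otimes4}\cA$. By minimality, $\widetilde\cA$ is orthogonal to $v\otimes v$ in each of the three complete pairings. We evaluate the quadratic form of \eqref{eq:wick} at $\widetilde\cA$.

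Since $e_{jl}\le2r$, the error and the terms with at most one pair are $\cO(rd_i^2)$. So are the terms with two pairs in which some $e_{jl}$ equals $1$. In the remaining terms $v_{jl}=v+\cO(\eta/t)$ for both pairs, where $\eta=\max\eta_j$. By orthogonality, they are
\[\lesssim r\,(1+t/\eta)\min(1,\eta/t)^2d_i^2\lesssim r\,d_i^2.\]
We conclude by applying \eqref{eq:abs} to $H_{i+1}$ in each of the four factors.
\end{proof}

\subsection{Comparison with the GOE}
We quote the fixed energy universality theorem \cite[Theorem 2.2]{LSY19}. Let $H'$ be a deterministic real symmetric $N'\times N'$ matrix of polynomially bounded norm. Assume that $N'^{-1}\Im\Tr(H'-z)^{-1}\asymp1$ for $|\Re z|\le g_2$ and $g_1\le\Im z\le10$. Assume also that, for some $c>0$,
\[g_1\ge N'^{c-1},\qquad g_2\le N'^{-c},\qquad N'^cg_1\le t'\le N'^{-c}g_2^2.\]
Let $\mathsf W$ be a GOE matrix with off-diagonal variance one. Then the correlation functions of $H'+\sqrt{t'/N'}\,\mathsf W$ at the energy $0$, rescaled by the free convolution density, converge to those of $\mathrm{Sine}_1$. This implies convergence in law. The density is $\pi^{-1}\Im\Tr(H'-\zeta)^{-1}$ at a point with $\Im\zeta\asymp t'$ and $|\zeta|\le Ct'\log N'$, see \cite[\S7]{LY17}.

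\begin{proof}[Proof of Theorem \ref{thm:crit}]
\textbf{1.} Let $t=t_*$ and $k=Nt\in[\theta^{-11},\theta^{-12}]$. By Propositions \ref{prop:iter} and \ref{prop:iso}, with probability $1-o(1)$ the matrix $H_m$ satisfies (P1) and $td_m\le\Lambda^{1/2}$. We fix such a matrix and put $F=(H_m-\ii t)^{-1}$, $\mu=|F|$.

By symmetry, the projection of $\mathcal C$ onto $\mathcal J$ for $\|\cdot\|_\mu$ has the form $\kappa_1\mathbf J_1+\kappa_2(\mathbf J_2+\mathbf J_3)$. With $\rho=t\mu^2=\Im F$, its coefficients solve
\begin{align*}
\textstyle\sum_x(\Tr Q_x\rho)^2&=\kappa_1(\Tr\rho)^2+2\kappa_2\Tr\rho^2,\\
\textstyle\sum_x\Tr(Q_x\rho Q_x\rho)&=\kappa_2(\Tr\rho)^2+(\kappa_1+\kappa_2)\Tr\rho^2.
\end{align*}
Both left-hand sides lie between $(2\kappa)^{-1}$ and $\cO(N)$. Moreover $\Tr\rho\asymp\varrho$ and $\Tr\rho^2\lesssim N^2/k$. Hence $\kappa_1,\kappa_2>0$ and $N^{-1}\lesssim\kappa_j\lesssim N^{-1}$.

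Let $\Pi'=\one(|H_m|\le T)$, let $\xi$ be a standard Gaussian, and set
\[\widetilde V:=\Pi'(\sqrt{\kappa_1}\,\xi+\sqrt{\kappa_2}\,\mathsf W)\Pi'.\]
Let $\cA$ be the difference of the covariance tensors of $V$ and $\widetilde V$. Since $\Tr\mu^2\lesssim N/t$ and $\Tr\mu^2(1-\Pi')\lesssim N/T$,
\begin{equation}\label{eq:small}
t\|\cA\|_\mu\lesssim\Lambda^{1/2}+(t/T)^{1/2}\lesssim\Lambda^{1/2}.
\end{equation}
Write $\cA[B]=\E(VBV-\widetilde VB\widetilde V)$ and $D_0:=\Pi'\cA[\Re F]\Pi'$. Explicitly,
\[D_0=\Pi'\Re\cS(F)\Pi'-(\kappa_1+\kappa_2)\Pi'\Re F-\kappa_2\Tr(\Pi'\Re F)\Pi'.\]
By (A3) and (P1), $D_0$ is a scalar multiple $\cO(1)$ of $\Pi'$, up to $\cO(\theta^3)$.

\textbf{2.} For $u\in[0,1]$ let $Z=\sqrt{tu}\,V+\sqrt{t(1-u)}\,\widetilde V-(1-u)tD_0$, and let $G$ be the resolvent of $H_m+Z$. W.o.p., \eqref{eq:half} holds for $Z$, and $\|\mu^{1/2}Z\mu^{1/2}\|_2^2\lesssim k$. For bounded $w$ and $G=G(w/\varrho)$, the proof of \eqref{eq:apriori} and the resolvent identity show that
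\[\|\wh G\|,\qquad\varrho^{-1}\|\wh{G^2}\|_1,\qquad\|\wh G-\wh{\Re F}\|_2\]
are all $\cO((k/|\Im w|)^C)$, with $C$ absolute.

Let $f\in C_c^\infty(\R)$ be real, with almost analytic extension $\tilde f$. Use the Helffer--Sj\"ostrand formula and Gaussian integration by parts. The $u$-derivative of $\E\exp(\ii\Tr f(\varrho(H_m+Z)))$ is then bounded by the expectations of integrals, against $|\bar\partial\tilde f|$, of
\[t\varrho^{-2}\big|\langle\cA,G^2\otimes G'^2\rangle\big|\qquad\text{and}\qquad t\varrho^{-1}\big|\Tr G^2(\cA[G]-D_0)\big|.\]
In the second expression, write $\cA[G]-D_0=\cA[G-\Re F]+D_1$. The matrix $D_1$ is $\cO(1)$ and $\Pi'D_1\Pi'=0$, so $t\|\mu^{1/2}D_1\mu^{1/2}\|\lesssim(t/T)^{1/2}$. The other terms are estimated by Cauchy--Schwarz and \eqref{eq:small}. The derivative is thus $\cO(k^C\Lambda^{1/2})$, which tends to $0$ since $c_1$ is small.

\textbf{3.} At $u=0$, the eigenvalues near $0$ are those of $H'+\sqrt{t\kappa_2}\,\mathsf W$ on the range of $\Pi'$. Here $H'$ equals $\Pi'H_m$, plus a scalar $\cO(t)$, plus a matrix of norm $\cO(t\theta^3)=o(t_m)$. By Lemma \ref{lem:reg}(ii), $N':=\operatorname{rank}\Pi'\asymp\varrho T$. For $|\Re z|\le T/2$, the eigenvalues discarded by $\Pi'$ contribute at most $C\varrho\Im z/T$ to $\Im\Tr(H_m-z)^{-1}$. Therefore
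\[\Im\Tr(H'-z)^{-1}\asymp\varrho\qquad\text{for }|\Re z|\le T/4,\quad t_m\le\Im z\le10T,\]
and this quantity is $\pi\varrho(1+o(1))$ when $\Im z=o(T)$. Conditionally on $\xi$, the quoted theorem applies to $H'/T$, with $g_1=t_m/T$, $g_2=N^{-1/10}$ and $t'=t\kappa_2N'/T^2$. Indeed, $t'$ equals $t/T$ up to powers of $L$. This completes the proof.
\end{proof}

\section{The long time propagator}\label{sec:prop}

Fix $E\in I$ and set $L:=h^{-4\varepsilon}$. Multiplying $\cT_a$ by $\ee^{-\ii s(E-E_0)/h}$ does not change $P_h^\omega$, so we may assume that $\sigma=p-E$. The time reversals of our flow boxes are again flow boxes, and we add them to the atlas. In this section
\[\cH:=h^{-1}(P_h-E)+Z,\qquad Z:=h^{-\varepsilon}\mathcal Q_{\ell_1}(\omega)+h^\gamma\mathcal Q_{\ell_2}(\xi),\qquad U(t):=\ee^{-\ii t\cH},\]
where the $\xi_x$ are centered Gaussians of variance at most one, independent of each other and of $\omega$.

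Let $\mathcal Y_\ell$ be the class of compactly microlocalized pseudodifferential operators whose symbols in flow box coordinates satisfy
\[|\partial_s^k\partial^{\mathbf a}_{\sigma,x}\mathsf b|\le C_{k,\mathbf a}(\ell\sqrt h)^{-|\mathbf a|}.\]
This does not depend on the box, because $\partial_s$ corresponds to the commutator with $\ii P_h/h$. Gaussian tail bounds and a union bound show that, w.o.p., both fields lie in $|\log h|\,\mathcal Y_{\ell_j}$. We denote this event by $\Omega$. It justifies the statement preceding \eqref{eq:ab}, and it implies
\begin{equation}\label{eq:ad}
\|\operatorname{ad}^k_{P_h/h}Z\|\le C_kL^{1/3},\qquad k\ge0.
\end{equation}

\subsection{Gaussian beams}
Given a box $a$, a point $|x|\le5b/2$ and a function $u(s,Y)$ supported in $|s|\le9s_0$, define
\[J_xu:=\cT_a^*\tau_x\big[h^{-n/4}u(s,y/\sqrt h)\big],\qquad\|u\|_{(k)}:=\sum_{j+|\mathbf a|+|\mathbf a'|\le k}\|(D_s/L)^jY^{\mathbf a}D_Y^{\mathbf a'}u\|_{L^2}.\]
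This state is concentrated along an orbit segment in $\Sigma_E$. We call it a \emph{unit beam} if $u$ is supported in $|s|\le2s_0$, $\|u\|_{L^2}\lesssim1$, and $\|u\|_{(k)}\le C_kL^{Ck}$ for all $k\ge1$. We fix a large integer $k_0$ depending on $d$.

\begin{lem}\label{lem:beam}
The following statements hold modulo $\cO(h^{1/2}\|u\|_{(k_0)})$ in $L^2$.
\begin{enumerate}
\item[(i)] $J_x$ is isometric, and $h^{-1}(P_h-E)J_xu=J_xD_su$.
\item[(ii)] If $B\in\mathcal Y_\ell$ has symbol $\mathsf b$, then $BJ_xu=J_x\tilde{\mathsf b}^{\rm w}(s,Y,D_Y)u$, where $\tilde{\mathsf b}(s,\cdot)=\mathsf b(s,0;x+\sqrt h\,\cdot)$.
\item[(iii)] Suppose that the segment has coordinates $(s+s',0;x')$ in another box. Then $J_xu=J_{x'}[\mathcal Mu(\cdot-s')]$, where $\mathcal M$ is a metaplectic operator in $Y$ quantizing the differential of the change of coordinates $x\mapsto x'$.
\end{enumerate}
\end{lem}

\begin{proof}
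The part of $u$ lying outside the region where $\cT_a$ is microlocally unitary is $\cO(h^{k_0/2}\|u\|_{(k_0)})$. This gives (i). For (ii), use Taylor's formula at $\sigma=0$, with $|\partial_\sigma\mathsf b|\le Ch^{-1/2}$ and $\|hD_su\|\le hL\|u\|_{(1)}$.

For (iii), the change of box has the form $(s,\sigma;x)\mapsto(s+s'(x,\sigma),\sigma;\varkappa_\sigma(x))$. It is quantized by an operator $\mathcal F(hD_s)$. Here $\mathcal F(\sigma)$ is a unitary quantization of $\varkappa_\sigma$ solving $hD_\sigma\mathcal F=-\mathcal F\Op_h(s'(\cdot,\sigma))$; compare \cite{SZ02}. Microlocally, the transition operator between the boxes also commutes with $hD_s$. It therefore differs from $\mathcal F(hD_s)$ by a unitary pseudodifferential factor with $s$-independent symbol. By (ii), this factor acts on the beam as a phase. By Duhamel's formula, $\mathcal F(hD_s)$ acts on the beam as $\mathcal F(0)\ee^{-\ii s'(x,0)D_s}$. Finally, $\mathcal F(0)$ acts on wave packets through its linearization, with error $\cO(h^{1/2})$ \cite{CR97}.
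\end{proof}

\subsection{Propagation up to logarithmic times}
The next result is a hyperbolic dispersion estimate in the spirit of \cite{Ana08,NZw09}. What matters here is that its constants do not depend on $\gamma$ or $\varepsilon$.

\begin{prop}\label{prop:log}
There are $c_0,c,C>0$ such that the following holds on $\Omega$, for unit beams $\psi,\psi'$ and $0\le t\le\mathsf t_1:=c_0|\log h|$. Let $\mathsf d$ be the distance between the segment of $\psi'$ and the image under $\Phi^t$ of the segment of $\psi$. Then
\[|\langle\psi',U(t)\psi\rangle|\lesssim\min\big(\ee^{-ct},\ \ee^{Ct}\sqrt h/\mathsf d\big)+h^{1/4}.\]
If $B\in\mathcal Y_\ell$ is microsupported in a tube $\{|s|\le s_0,\ |x-x_0|\le C\ell\sqrt h\}$, then
\[\|BU(t)\psi\|\lesssim\ell^{n/2}\ee^{-ct}+h^{1/4}.\]
\end{prop}

\begin{proof}
\textbf{1.} Divide time into steps of length $s_0$. At the start of each step, use Lemma \ref{lem:beam}(iii) to pass to a box whose core contains the midpoint of the segment. During the step, solve
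\begin{equation}\label{eq:model}
\ii\partial_tu=\big(D_s+\mathsf z^{\rm w}(s,Y,D_Y)\big)u,
\end{equation}
where $\mathsf z$ is the real symbol associated with $Z$ by Lemma \ref{lem:beam}(ii). It satisfies $|\partial_s^k\mathsf z|\le L$, and $|\partial_s^k\partial^{\mathbf a}\mathsf z|\le Lh^\gamma$ for $|\mathbf a|\ge1$. Commuting $Y$, $D_Y$ and $D_s/L$ with \eqref{eq:model}, we see that $\|u\|_{(k_0)}$ grows by at most a constant factor per step. By Duhamel's formula and unitarity, if $c_0$ is small,
\[U(t)\psi=J_{x(t)}u_t+\cO(h^{1/4}),\qquad\|u_t\|_{(k_0)}\lesssim\ee^{Ct}.\]

\textbf{2.} At each step, make a bounded linear symplectic change of variables so that the unstable space is horizontal and the stable space is vertical. The operators $\mathcal M$ then become, up to phases, dilations $f\mapsto|\det A|^{-1/2}f(A^{-1}Y)$. Their products expand exponentially.

We use the modulation norm $\|f\|_*=\sum_{j\in\mathbf Z^n}\|\vartheta_0(D_Y-j)f\|_{L^\infty}$, where the functions $\vartheta_0(\cdot-j)$ form a smooth compactly supported partition of unity. It dominates $\|f\|_{L^\infty}$ and is dominated by $\|f\|_{H^{k_0}}$. A dilation with $\|A^{-1}\|\le1$ does not increase the diameter of Fourier supports, so its norm is at most $C|\det A|^{-1/2}$. A Weyl operator has norm bounded by finitely many derivatives of its symbol \cite[Theorem 14.5.2]{Gro01}.

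Consider a block of $j_0$ steps, with $j_0$ fixed, and follow a characteristic of $\partial_t+\partial_s$. The evolution in $Y$ is the product of the dilations, times the propagator of a symbol $\mathsf z_t$ whose derivatives are $\cO(h^\gamma)$. Put $\mathsf w=\exp(-\ii\int\mathsf z_t\dd t)$. Then $|\mathsf w|=1$, the derivatives of $\mathsf w$ are $\cO(h^\gamma)$, and $\mathsf z_t\#\mathsf w-\mathsf z_t\mathsf w$ is $\cO(h^\gamma)$ with all its derivatives. By Duhamel's formula, for small $h$ the propagator has norm at most $C$ for $\|\cdot\|_*$, with $C$ independent of $j_0$. If $j_0$ is large, each block thus has norm at most $\frac12$. In the adapted variables we obtain
\[\|u_t\|_{L^2_sL^\infty_Y}\lesssim\ee^{-ct}.\]

\textbf{3.} The bound for $B$ now follows from Lemma \ref{lem:beam}(ii). If the two segments are at a macroscopic distance, the scalar product is $\cO(h^{1/4})$. Otherwise we move $\psi'$ to the current box. The $L^\infty$ estimate gives the bound $\ee^{-ct}$, and the first moments give the bound $\ee^{Ct}\sqrt h/\mathsf d$.
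\end{proof}

\subsection{Propagation up to polynomial times}
Beyond $\mathsf t_1$ we no longer describe the propagator. We use instead that the bumps are nonnegative, so that $U(t)$ is bounded and holomorphic when their coefficients lie in the lower half-plane.

\begin{prop}\label{prop:poly}
There is $c_2>0$ such that the following holds if $\gamma$ is small enough. For deterministic unit beams $\psi,\psi'$, w.o.p.,
\[|\langle\psi',U(t)\psi\rangle|\lesssim t^{1/2}h^{c_2},\qquad\mathsf t_1\le t\le h^{-1}.\]
\end{prop}

\begin{proof}
\textbf{1.} Group the lattice points into cubes with $\lfloor\ell_1\rfloor$ points per side, and index by $j$ the cubes lying in $|x|\le3b/2$. Let $\xi_j$ be the normalized sum of the $\omega_x$ in the cube $j$. Then
\[\cH=\cH'+\sum_j\xi_jB_j,\]
where the $\xi_j$ are standard Gaussians, independent of each other and of $\cH'$. The operators $B_j\in h^{-\varepsilon}\mathcal Y_{\ell_1}$ are nonnegative, and $\sum B_j\le L$. The symbol of $B_j$ is at least $ch^{-\varepsilon}$ for $|s|\le3s_0/4$, $\sigma$ small, and $x$ in the tripled cube.

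Choose $\chi_j\in\mathcal Y_{\ell_1}$, microsupported in the core and the doubled cube, with $\sum\chi_j=1$ microlocally near $\Sigma_E$. We claim that on $\Omega$
\begin{equation}\label{eq:damp}
\|\ee^{-\ii t(\cH-\ii B_j)}\chi_j\|=\cO(h^\infty),\qquad t\ge s_0/8.
\end{equation}
Let $u(t)$ be this operator applied to a unit vector. Take nested cutoffs $\chi_j\prec A_0\prec A_1\prec\cdots$ in $\mathcal Y_{\ell_1}$, and let $A_k(t)$ be their transports by the unperturbed evolution. The commutator $[Z-\ii B_j,A_k(t)]$ has norm $\cO(h^\gamma)$ and microsupport disjoint from that of $A_{k-1}(t)$. By induction, $\|(1-A_k(t))u(t)\|\le C_kh^{k\gamma/2}$ for $t\le s_0/8$. G{\aa}rding's inequality then gives
\[\partial_t\|u\|^2=-2\langle u,B_ju\rangle\le-ch^{-\varepsilon}\|u\|^2+\cO(h^\infty).\]
This proves \eqref{eq:damp} at $t=s_0/8$. For later times the semigroup is a contraction.

\textbf{2.} Normalize $\psi,\psi'$. Set $f=\langle\psi',U(t)\psi\rangle$ and
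\[f_j=\langle\psi',U(t-\mathsf t_1/2)\chi_jU(\mathsf t_1/2)\psi\rangle.\]
By \eqref{eq:ad}, the state $U(\mathsf t_1/2)\psi$ is microlocalized on $\Sigma_E$, so $f=\sum f_j+\cO(h^\infty)$ on $\Omega$. Apply Proposition \ref{prop:log} to slightly larger cutoffs than the $\chi_j$, and use $\sum\chi_j\chi_j^*\le C$. For small $\gamma$ this gives $\sum|f_j|^2\le h^{6c_2}$ on $\Omega$, with $c_2$ depending only on $c_0$ and $c$. Duhamel's formula gives $\sum|\partial_{\xi_j}f|\le Lt$.

Let $\E_j$ be the expectation in $\xi_j$, and let $q\ge1$ be an integer. Shifting the contour from $\xi_j$ to $\xi_j-\ii$ and using \eqref{eq:damp}, we find $\E|\E_j[f_jf^{q-1}]|=\cO(h^\infty)$. By Cauchy--Schwarz and the Poincar\'e inequality in each variable,
\begin{align*}
\E|f|^{2q}&=\sum_j\E\big[(\bar f^q-\E_j\bar f^q)f_jf^{q-1}\big]+\cO(h^\infty)\\
&\le qLt\,h^{3c_2}\,\E|f|^{2q-2}+\cO(h^\infty).
\end{align*}
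The result follows from Markov's inequality and a net in $t$.
\end{proof}

Fix $\delta_0>0$, small compared with $\gamma$. Put $\Lambda_0:=h^{\delta_0}$ and define $\mathsf t_2$ by $\ee^{-c\mathsf t_2}=\Lambda_0$. Let $\vartheta\in C_c^\infty(-2,2)$ be even and equal to $1$ on $[-1,1]$. The long time part of the resolvent is given by the function
\[f_z(\lambda):=\ii\int_0^\infty(1-\vartheta(t/\mathsf t_2))\ee^{-\ii t(\lambda-z)}\dd t.\]
Take $\gamma_0\le c_2/10$. By Propositions \ref{prop:log} and \ref{prop:poly}, for deterministic unit beams we have, w.o.p.,
\begin{equation}\label{eq:long}
\langle\psi',f_z(\cH)\psi\rangle=\cO(\Lambda_0),\qquad\Im z\ge h^{5\gamma}.
\end{equation}

\section{Proof of the main results}\label{sec:ver}

We drop $\ell_2$ from the notation $\bq_{x,\ell_2}$ and $B_{x,\ell_2}$. We write $\bq$ for the operator $\bq_0$ in the variable $Y$, and we put $\mathfrak n_j:=(2\pi)^n\Tr\bq^j\asymp\ell_2^{2n}$ for $j=1,2$.

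\subsection{Energy localization}
Choose a smooth partition of unity $(\zeta_a)$ on $\Sigma_E$, indexed by the original boxes. We take $\zeta_a$ supported in $\{|s|<s_0,\ |x|<2b\}$ and positive on $\{|s|\le s_0/2,\ |x|\le3b/2\}$. Set
\[w_x:=\Big(\int\zeta_a(s,x)\dd s\Big)^{1/2}\le1,\qquad T:=h^{2\gamma}\ell_2^{-2n}\mathfrak n_2\asymp h^{2\gamma}.\]
Write $\omega_x'=w_xg_x+(1-w_x^2)^{1/2}g'_x$ with independent standard Gaussians. Then $h^{-1}(P_h^\omega-E)=\cH_T$, where
\[\cH_\tau=\cH_0+\sqrt\tau\sum_xg_x\,\mathfrak n_2^{-1/2}w_xB_x\]
and $\cH_0$ is independent of $(g_x)$. The results of \S\ref{sec:prop} apply to each $\cH_\tau$. By Fubini's theorem, for $\cH_0$ in an event of overwhelming probability, they hold w.o.p.\ conditionally on $\cH_0$. We fix such an $\cH_0$.

Let $\Pi_L=\one(|\cH_0|\le L)$, and let $H$ be the restriction of $\cH_0$ to its range. By the sharp Weyl law for $P_h$, this range has dimension $N\asymp Lh^{-n}$. Let $\mathcal E$ be the span of the products of $\ee^{\ii\pi js/s_0}$, $|j|\le L^2$, with Hermite functions of degree at most $L$, in $L^2([-s_0,s_0]\times\R^n)$. Define
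\[W_x:=J_x(\chi\otimes\bq^{1/2})|_{\mathcal E},\qquad Q_x:=\mathfrak n_2^{-1/2}w_x\,\Pi_L\big(W_xW_x^*+\overline{W_xW_x^*}\big)\Pi_L.\]
The operator $W_x$ maps unit vectors to unit beams. By \eqref{eq:ad} and $\ee^{-L/\ell_2^2}=\cO(h^\infty)$, we have $\Pi_LB_x^+=\Pi_LW_xW_x^*+\cO(h^\infty)$.

We now compare $\cH_\tau$ with $H+\sqrt\tau V$. Let $Z'=\cH_\tau-\cH_0$, and interpolate linearly between $\cH_0+Z'$ and $\cH_0+\Pi_LZ'\Pi_L$. The $k$-fold commutators of these perturbations with $\cH_0$ have norm at most $C_kL^{k/3}$. Hence a normalized eigenvector $u$ with eigenvalue in $[-L^{1/2},L^{1/2}]$ satisfies $\|\cH_0^ku\|\le C_kL^{k/2}$. It follows that $(1-\Pi_L)u$ and $(1-\Pi_L)Z'u$ are $\cO(h^\infty)$. There are two consequences.
\begin{itemize}
\item By the Hellmann--Feynman formula, the bounded eigenvalues of $\cH_T$ and $H+\sqrt TV$ agree up to $\cO(h^\infty)$.
\item For $|z|\le1$ and $\Im z\ge T^2$, the function $f_z$ is $\cO(h^\infty)$ outside $[-L^{1/2},L^{1/2}]$. Therefore $f_z(\cH_\tau)=f_z(H+\sqrt\tau V)\Pi_L+\cO(h^\infty)$.
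\end{itemize}

We will verify Assumption \ref{as:2}, with $L^C$ in place of $L$ and $\delta=\delta_0/(4d)$. Then $\Lambda\ge\Lambda_0^{1/4}$, so any error $\cO(\Lambda_0^{1/2})$ is acceptable. Let
\[R:=\ii\int_0^\infty\vartheta(t/\mathsf t_2)\ee^{-\ii t\cH_0}\dd t,\]
which commutes with $\Pi_L$. By Duhamel's formula, the short time part of $(H+\sqrt\tau V-z)^{-1}$ equals $\Pi_LR+\cO(|z|+h^\gamma)$. Together with \eqref{eq:long}, this proves (A2). It also gives
\begin{equation}\label{eq:kato}
\|\one(|\cH_0|\le w)W_x\|^2\le2w\,\|W_x^*\Im(\cH_0-\ii w)^{-1}W_x\|\lesssim w,\qquad w\ge T.
\end{equation}
All of (A1) is clear, except for the eigenvalue count, which is proved below.

\subsection{The self-energy}
Let $\rho_x\in\Sigma_E$ be the point with coordinates $(0,0;x)$. We say that $x\in X$ is \emph{bad} if $\operatorname{dist}(\Phi^t\rho_x,\rho_x)\le\sqrt h\,\ee^{C_1\mathsf t_2}$ for some $t\in[s_0/2,3\mathsf t_2]$. Here $C_1$ is a large constant. Let $\mathsf z_x(s)$ be the value at $(s,0;x)$ of the symbol of the perturbation $Z$ in $\cH_0$, and put $\varphi_x(s)=\int_0^s\mathsf z_x$.

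\begin{lem}\label{lem:local}
There are at most $\Lambda_0^{-C}$ bad points. If $x$ is not bad and $J_xu,J_xu'$ are unit beams, then
\[\langle J_xu',RJ_xu\rangle=\ii\iint_{s'<s}\ee^{-\ii(\varphi_x(s)-\varphi_x(s'))}\langle u'(s),u(s')\rangle\dd s\dd s'+\cO(\Lambda_0).\]
The matrix elements of $R$ between $J_xu$ and $\overline{J_xu'}$ are $\cO(\Lambda_0)$.
\end{lem}

\begin{proof}
By the Anosov closing lemma, a bad point lies within $C\sqrt h\,\ee^{C_1\mathsf t_2}$ of a periodic orbit of period at most $3\mathsf t_2+1$. There are at most $\ee^{C\mathsf t_2}$ such orbits, which gives the count.

For $t\le5s_0$, the beam evolves by \eqref{eq:model}. There we may replace $\mathsf z^{\rm w}$ by $\mathsf z_x(s)$, with error $\cO(h^\gamma)$. This produces the double integral. If $x$ is not bad, later times contribute $\cO(\Lambda_0)$ by Proposition \ref{prop:log}.

Let $\iota$ denote the time reversal of $T^*M$. Since $\Phi^{-t}\iota=\iota\Phi^t$, we have
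\[\operatorname{dist}(\Phi^{t/2}\rho,\iota\Phi^{t/2}\rho)\le C\ee^{C|t|}\operatorname{dist}(\Phi^t\rho,\iota\rho).\]
The left-hand side is bounded below because $\Sigma_E$ avoids the zero section. Proposition \ref{prop:log} gives the last claim.
\end{proof}

We choose $\delta_0$ so small that the number of bad points is at most $\Lambda_0T^{-1/4}$. Since $\Im R$ is a Schwartz function of $\cH_0$, it is unaffected by $\Pi_L$, up to $\cO(h^\infty)$. If $x$ is not bad, the lemma gives
\begin{equation}\label{eq:imR}
2\langle J_xu',(\Im R)J_xu\rangle=\Big\langle\int\ee^{\ii\varphi_x}u'\dd s,\int\ee^{\ii\varphi_x}u\dd s\Big\rangle+\cO(\Lambda_0).
\end{equation}

\begin{prop}\label{prop:A3}
Conditions {\rm(A1)} and {\rm(A3)} hold, with $\varrho=h\varrho_h(E)(1+o(1))$.
\end{prop}

\begin{proof}
\textbf{1.} By Poisson summation of the Gaussian symbols, for $j=1,2$,
\[\Xi_j:=\mathfrak n_j^{-1}\sum_xw_x^2\,\cT_a^*(\chi^2\otimes\bq_x^j)\cT_a=\Op_h(\mathsf b)+\cO(h^{1/2}),\]
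where $\mathsf b$ is a fixed smooth symbol equal to $\sum_a\chi(s)^2w_x^2$ on $\Sigma_E$. In each box, $\chi^2w_x^2-\zeta_a$ has zero integral in $s$. Hence $\mathsf b-1=H_p\mathsf g$ on $\Sigma_E$, for some smooth $\mathsf g$. Since $[Z,\Op_h(\mathsf g)]=\cO(h^{1/2})$, the compression of $\Xi_j-1$ by $\Pi_L$ equals that of $\ii[\cH_0,\Op_h(\mathsf g)]$, up to $\cO(h^{1/2})$. Thus
\begin{equation}\label{eq:shell}
\one(|H|\le w)(\Xi_j-1)\one(|H|\le w)=\cO(w+h^{1/2}).
\end{equation}

Take $c_x=\mathfrak n_2^{1/2}w_x/(2\mathfrak n_1)$. Then $\sum c_xQ_x$ is the compression of $\frac12(\Xi_1+\overline\Xi_1)$, which proves the second inequality of (A3). Taking traces in \eqref{eq:shell} and using \eqref{eq:kato} proves the eigenvalue count in (A1) for $w\le L^{-C}$. For larger $w$ the count is trivial. By \eqref{eq:imR},
\[\pi\varrho=\sum_x\frac{w_x^2}{2\mathfrak n_1}\Tr\bq+\cO(N\Lambda_0)=\frac{\mu_{\rm L}(\Sigma_E)}{2(2\pi h)^n}(1+o(1)).\]

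\textbf{2.} Let $u$ be a unit vector in the range of $\Pi$, and put $u_x(s)=\bq_x^{1/2}(\cT_au)(s)$. We have $\|\cH_0u\|\le T^{1/4}$. As in Lemma \ref{lem:beam}, the operator $\cH_0$ acts on $\cT_au$ as $D_s+\mathsf z^{\rm w}$, up to $\cO(h^{1/2})$. The symbolic calculus gives $\sum_x(\mathsf z^{\rm w}-\mathsf z_x)\bq_x(\mathsf z^{\rm w}-\mathsf z_x)\lesssim h^{2\gamma}$. Integrating the resulting equation for $(D_s+\mathsf z_x)u_x$, we obtain
\begin{equation}\label{eq:transport}
\sum_x\int_{-s_0}^{s_0}\|u_x(s)-\ee^{-\ii\varphi_x(s)}u_x(0)\|^2\dd s\lesssim T^{1/2}.
\end{equation}
Recall that $\int\chi^2=1$. By Lemma \ref{lem:local} and \eqref{eq:transport}, the three quantities
\[\langle u,B_x^+RB_x^+u\rangle,\qquad\tfrac\ii2\langle u_x(0),\bq_xu_x(0)\rangle,\qquad\tfrac\ii2\langle u,\cT_a^*(\chi^2\otimes\bq_x^2)\cT_au\rangle\]
agree up to errors whose sum over the points that are not bad is $\cO(\Lambda_0)$. For the first and third quantities, the bad points contribute $\cO(\Lambda_0)$ by \eqref{eq:kato}. The same holds for the conjugate bumps, and the cross terms are negligible by Lemma \ref{lem:local}. Hence
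\[\Pi\cS(R)\Pi=\tfrac\ii2\Pi(\Xi_2+\overline\Xi_2)\Pi+\cO(\Lambda_0)=\ii\Pi+\cO(\Lambda_0).\qedhere\]
\end{proof}

\subsection{Absence of approximate symmetries}
Let $X'\subset X$ be the set of points with $|x|\le3b/2$, so that $w_x\ge c$ on $X'$. To $(x,+)$ we associate the orbit segment $|s|\le s_0/2$ through $\rho_x$, and to $(x,-)$ its time reversal. Two elements $i,j$ of $X'\times\{\pm\}$ are \emph{neighbors}, written $i\sim j$, if their segments come within $C_2\sqrt h$ of each other. Here $C_2$ is a large constant. Each element has a bounded number of neighbors.

\begin{lem}[Discrete Poincar\'e inequality]\label{lem:poincare}
For any complex numbers $(c_i)$,
\[\inf_{c\in\C}\sum_i|c_i-c|^2\lesssim\sum_{i\sim j}|c_i-c_j|^2.\]
\end{lem}

\begin{proof}
For every $\varepsilon>0$, the resolvent of $H_p$ on $\Sigma_E$ extends meromorphically near $0$ as a map $H^\varepsilon\to H^{-\varepsilon}$ \cite{FS11}; see \cite[\S2]{Gui17}. The flow preserves volume and is ergodic. The pole at $0$ is therefore simple, and its residue is the projector onto constants. Denoting by $\langle f\rangle$ the mean of $f$, we get
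\begin{equation}\label{eq:FS}
\|f-\langle f\rangle\|_{L^2}^2\le C_\varepsilon\|H_pf\|_{H^\varepsilon}\|f-\langle f\rangle\|_{H^\varepsilon}.
\end{equation}

In each box, including the reversed ones, interpolate the $c_i$ by an $s$-independent function $f_a$, using a partition of unity at scale $\sqrt h$. Let $f=\sum\zeta_a'f_a$, where $(\zeta'_a)$ is a fixed partition of unity subordinate to the cores. Put $S^2=h^n\sum_{i\sim j}|c_i-c_j|^2$. On the support of $\zeta'_{a_0}$ we have $H_pf=\sum_a(H_p\zeta'_a)(f_a-f_{a_0})$. Therefore
\[\|H_pf\|_{L^2}+\sqrt h\,\|\nabla H_pf\|_{L^2}+\sqrt h\,\|\nabla f\|_{L^2}\le CS.\]
By interpolation, \eqref{eq:FS} gives $\|f-\langle f\rangle\|_{L^2}\le C_\varepsilon h^{-\varepsilon}S$. Finally, $h^n\sum|c_i-\langle f\rangle|^2\le C\|f-\langle f\rangle\|_{L^2}^2+CS^2$.
\end{proof}

\begin{prop}\label{prop:A4}
Condition {\rm(A4)} holds.
\end{prop}

\begin{proof}
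With $\nu,t,\Gamma$ as in (A4), put
\[\rho=\nu^2/t,\qquad Z_x=(2\rho)^{1/2}\Pi_L(W_x,\overline W_x),\qquad Y_x=Z_xZ_x^*.\]
Then $\sum Y_x\lesssim1/t$. It suffices to find $c\in\C$ with
\[\|(\Gamma-c)\rho^{1/2}\|_2^2\lesssim\mathfrak e:=\sum_{x\in X'}\|[Y_x,\Gamma]\|_2^2+\Lambda_0t^{-1}\|\Gamma\|_2^2.\]

\textbf{1.} Let $x\in X'$ not be bad. By \eqref{eq:long}, \eqref{eq:imR} and Lemma \ref{lem:local}, $Z_x^*Z_x$ is within $\cO(\Lambda_0)$ of the direct sum of
\[|\chi\ee^{-\ii\varphi_x}\rangle\langle\chi\ee^{-\ii\varphi_x}|\otimes\bq\]
and its conjugate. Thus $Y_x$ has two eigenvalues $1+\cO(\Lambda_0)$, separated from the others by a gap $\asymp\ell_2^{-2}$. The corresponding spectral projector $P_x$ satisfies $\|[P_x,\Gamma]\|_2\lesssim\|[Y_x,\Gamma]\|_2$.

Let $e$ be the ground state of the harmonic oscillator in $Y$. Define
\[\psi_x=J_x(\chi^2\ee^{-\ii\varphi_x}\otimes e),\qquad v_x=(2\rho)^{1/2}\Pi_L(\psi_x,\overline\psi_x):\C^2\to\C^N.\]
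There is an isometry $\tilde v_x=v_x+Z_x\,\cO(\Lambda_0)$ onto the range of $P_x$. Let $\mathsf c_x$ be the $2\times2$ matrix $\tilde v_x^*\Gamma\tilde v_x$. For bad $x$, let $\mathsf c_x=0$.

We have $\sum\|\Gamma Z_x\|_2^2\lesssim t^{-1}\|\Gamma\|_2^2$, and likewise for $\Gamma^*$. Each bad point contributes $\cO(\|\Gamma\|_2^2)$ to the sums below, so bad points are negligible throughout. We obtain
\begin{equation}\label{eq:cx}
\sum_x\big(\|\Gamma v_x-v_x\mathsf c_x\|^2+\|v_x^*\Gamma-\mathsf c_xv_x^*\|^2\big)\lesssim\mathfrak e,\qquad\sum_x\|\mathsf c_x\|^2\lesssim t^{-1}\|\Gamma\|_2^2.
\end{equation}

\textbf{2.} Let $x,x'$ carry neighboring segments, and let $o_{xx'}=v_x^*v_{x'}$. Computing $v_x^*\Gamma v_{x'}$ in two ways gives
\[\sum\|\mathsf c_xo_{xx'}-o_{xx'}\mathsf c_{x'}\|^2\lesssim\mathfrak e.\]
By \eqref{eq:imR} and Lemma \ref{lem:beam}(iii), $o_{xx'}$ is within $\cO(\Lambda_0)$ of a diagonal or antidiagonal matrix. The nonzero entries of that matrix are overlaps of Gaussians with bounded shapes and centers, so their moduli are bounded below. The diagonal entries of the $\mathsf c_x$, indexed by $X'\times\{\pm\}$, therefore satisfy $\sum_{i\sim j}|c_i-c_j|^2\lesssim\mathfrak e$.

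If $x,x'$ lie in the same box, then $o_{xx'}=\operatorname{diag}(o,\bar o)+\cO(\Lambda_0)$, where $o$ is the overlap of the coherent states centered at $x$ and $x'$. So the off-diagonal entries of $\mathsf c_x$ are transported with the factors $(o/\bar o)^{\pm1}$. Around a lattice square in a plane of conjugate variables, which has area $h$, these factors multiply to $\ee^{\pm2\ii}\ne1$. Hence the off-diagonal entries have squared sum $\cO(\mathfrak e)$.

By Lemma \ref{lem:poincare} and \eqref{eq:cx}, there is $c\in\C$ such that
\begin{equation}\label{eq:cfinal}
\sum_{x\in X'}\|(\Gamma-c)\rho^{1/2}\Pi_L\psi_x\|^2\lesssim\mathfrak e,\qquad N|c|^2\lesssim t^{-1}\|\Gamma\|_2^2+\mathfrak e.
\end{equation}

\textbf{3.} The coherent states centered on $\sqrt h\,\mathbf Z^{2n}$ form a frame \cite[Theorem 7.5.3]{Gro01}, and the cores cover $\Sigma_E$. With \eqref{eq:transport}, this gives
\[\Pi\le C\sum_{x\in X'}\Pi\psi_x\psi_x^*\Pi,\qquad\sum_{x\in X'}\psi_x\psi_x^*\le C.\]
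Also $\rho(1-\Pi)\le CT^{1/2}$. By \eqref{eq:cfinal},
\[\|(\Gamma-c)\rho^{1/2}\|_2^2\lesssim\mathfrak e+T^{1/2}\big(\|\Gamma\|_2^2+N|c|^2\big)\lesssim\mathfrak e.\qedhere\]
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We choose $\gamma\le\gamma_0$ first, then $\delta_0$, and finally $\varepsilon$ so small that $L^C\le N^{\varepsilon_0}$, with $\varepsilon_0$ given by Theorem \ref{thm:crit}. These choices are uniform in $E\in I$. For $\cH_0$ in an event of overwhelming probability, we have verified Assumption \ref{as:2}. Conditionally on any sequence of such $\cH_0$, the eigenvalues of $\varrho(H+\sqrt TV)$ thus converge in law to $\mathrm{Sine}_1$. Near $0$, the eigenvalues of $H+\sqrt TV$ are $h^{-1}(E_j^\omega-E)+\cO(h^\infty)$, and $\varrho\sim h\varrho_h(E)$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $f\in C_c(0,\infty)$ and $A\ge1$. For $E\in I$ put
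\[S_A(E)=\frac1A\sum_{0\le\varrho_h(E)(E_j^\omega-E)\le A}f\big(\varrho_h(E)(E^\omega_{j+1}-E^\omega_j)\big).\]
This variable is bounded by a constant depending only on $f$. By Theorem \ref{thm:main}, it converges in law to the same functional of $\mathrm{Sine}_1$. That process is ergodic under translations. So as $A\to\infty$, the limit tends in $L^1$ to the integral $\mathfrak m(f)$ of $f$ against the GOE spacing distribution. By dominated convergence,
\[\lim_{A\to\infty}\limsup_{h\to0}\int_I\E|S_A(E)-\mathfrak m(f)|\dd E=0.\]
Up to $o(h^{-d})$, the integral $\int_IS_A\varrho_h\dd E$ is the sum of $f$ over the unfolded spacings in $I$. By Weyl's law, the number of these spacings is $(1+o(1))\int_I\varrho_h\dd E$. This proves vague convergence on $(0,\infty)$, in probability. The limit is a probability measure, so the convergence is weak. The last assertion follows by choosing, for each $h$, a typical realization in $\Omega$.
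\end{proof}

\end{document}
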